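\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\rad}{rad}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fB}{\mathfrak{B}}
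\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Kos}{\mathrm{Kos}}
\newenvironment{proof}{\noindent\textit{Proof.}\,}{\hfill$\square$\vskip5pt}

\begin{document}

\title{A sheaf that lifts to no resolution of a rational singularity, and the
telescope conjecture for finite dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The derived direct image along a resolution of rational singularities is shown
not to be essentially surjective on bounded derived categories of coherent
sheaves. The example is a sheaf of length three on a projective variety with
one singular point. The obstruction combines a non-nilpotent cohomology class
on the singular variety with a failure of Nakayama's lemma. The same failure
disproves the telescope conjecture for the derived category of a finite
dimensional algebra of global dimension two and for the stable category of a
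symmetric algebra. Hence Krause and Solberg's conjecture on cotorsion pairs
over Artin algebras is false.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Resolving a singular object by a regular one raises the question how much of
the former can be recovered from the latter. For finite dimensional algebras,
Chen, Fang, Kerner, Koenig and Yamagata \cite{CFKKY} measure this by rigidity
dimension. They bound it by the following idea \cite[Section 3.2]{CFKKY}.
Cohomology on the regular side is bounded, so a class on the singular side none
of whose powers vanish forces a discrepancy with every resolution. In this
article a non-nilpotent class also enters an obstruction, for resolutions of
algebraic varieties.

Let $\pi:\widetilde X\to X$ be a resolution of a variety with rational
singularities, in characteristic zero. The localisation conjecture of Bondal
and Orlov (\cite[Section 5]{BO}, \cite[Conjecture 1.9]{Ef}) is divided in
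\cite{MS} into two statements:
\begin{itemize}
\item[(a)] $\Db(\widetilde X)/\ker\RR\pi_*\to\Db(X)$ is fully faithful;
\item[(b)] $\RR\pi_*:\Db(\widetilde X)\to\Db(X)$ is essentially surjective.
\end{itemize}
Both hold for cones over projectively normal smooth Fano varieties \cite{Ef},
for resolutions with fibres of dimension at most one \cite{BKS}, for quotient
singularities \cite{PS} and for quasi-projective threefolds \cite{SS}.

Our subject is (b). It is the weaker statement, since it follows from (a)
\cite[Corollary 1.3]{MS}, and two approximations to it are true for every $X$.
Kawamata showed that each object of $\Db(X)$ is a direct summand of a direct
image (see \cite[Introduction]{MS}). Mauri and Shinder
\cite[Theorem 1.2]{MS} showed that each object is obtained from direct images
by cones alone. So neither supports nor Grothendieck groups can obstruct (b).
\medskip

We will show that {\bf essential surjectivity} nevertheless fails. There is a
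projective variety with a single singular point, which is rational, and a
subscheme of length three whose structure sheaf is not a direct image from any
resolution (Theorem \ref{main}).

The method also settles a problem on finite dimensional algebras. The
{\bf telescope conjecture} for a compactly generated triangulated category says
that its smashing subcategories are generated by compact objects. It holds for
derived categories of commutative noetherian rings \cite{Ne} and of hereditary
rings \cite{KSt}, and Keller \cite{Ke} disproved it for a non-noetherian ring.
Krause and Solberg \cite{KS} conjectured a version for cotorsion pairs over
Artin algebras. That version is known when the right hand class has bounded
injective dimension \cite{AST}, and a variant with countably generated modules
is proved in \cite{SSt}. We disprove the conjecture of Krause and Solberg over
every field. We also give an algebra of dimension $23$ and global dimension two
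whose derived category violates the telescope conjecture (Theorem \ref{tel}).
We are not aware of earlier finite dimensional counterexamples.
\medskip

Both theorems use a non-zero solution of $g=ag^2b$ in an ideal that behaves
like a Jacobson radical. An equation of this shape underlies the simple radical
ring of S\k{a}siada and Cohn \cite{SC}. Our solution lies in a positive cone of
the affine group of the line, a device from Dubrovin's work on chain domains
(see \cite{AT,BD}). The connection between idempotent ideals and smashing
subcategories is due to Keller \cite{Ke} and Krause \cite{Kr}. Encoding a
presentation in a quiver with three vertices is due to Neeman, Ranicki and
Schofield \cite{NRS}. As in \cite{CFKKY}, a non-nilpotent class
appears. It is here a self-extension of the residue
field at the singular point, and its powers move an obstruction through
arbitrarily many cohomological degrees.
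\medskip

Section \ref{sec:ring} provides the ring containing $g$. Section
\ref{sec:images} uses it to twist coherent cohomology, and then proves the
result on direct images. Section \ref{sec:tel}, which needs only Section
\ref{sec:ring}, treats the telescope conjecture.
\bigskip

{\bf Notation.} The ground field is $k$. It has characteristic zero in
Subsection \ref{sub:comm} and Section \ref{sec:images}, and is arbitrary
elsewhere. Varieties are integral and quasi-projective. We write $\Db(Y)$ for
the bounded derived category of coherent sheaves, and $\Db_Z(Y)$ for the
subcategory of complexes with cohomology supported on a closed subset $Z$. The
latter is also the bounded derived category of coherent sheaves supported on
$Z$. Hypercohomology is denoted by $\HH$. Given a finite ordered affine open
cover, $\check C(-)$ is the total \v{C}ech complex, with its cup product. It
computes $\HH$ also for unbounded complexes of quasi-coherent sheaves. Tensor
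products and commutators of graded objects follow the Koszul sign rule. Matrix
units are denoted by $E_{ij}$.

\section{A coefficient ring}\label{sec:ring}

We construct a ring $\Lambda$ with homomorphisms to $k$ and to a skew field
$\DD$. Exactness of complexes passes from $k$ to $\DD$, although
$\ker(\Lambda\to k)$ contains an idempotent ideal that survives in $\DD$.

\subsection{Definition and basic properties}

Let $\mathrm{Aff}$ be the group, under composition, of the maps
$u\mapsto 4^iu+c$ of $\mathbb Q$, where $i\in\mathbb Z$ and $c\in\mathbb Q$.
Its group algebra is a skew Laurent polynomial ring over the commutative domain
$k[\mathbb Q]$. So it is a left and right Ore domain; let $\DD$ be its skew
field of fractions. All maps in $\mathrm{Aff}$ are increasing, and therefore
\begin{equation}\label{incr}
(\gamma\gamma')(0)>\gamma(0)\quad\text{whenever }\gamma'(0)>0.
\end{equation}
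Let $\Lambda_+$ be the span of the group elements $\gamma$ with $\gamma(0)>0$.
By (\ref{incr}), $\Lambda:=k\oplus\Lambda_+$ is a subalgebra of $\DD$, and
$\Lambda_+$ is an ideal of $\Lambda$ with quotient $k$. The maps
\[
g(u)=u+1,\qquad a(u)=(u+1)/4,\qquad b(u)=4u+1
\]
belong to $\Lambda_+$ and satisfy
\begin{equation}\label{sas}
g=ag^2b.
\end{equation}

\begin{lem}\label{spec}
$(1)$ For every square matrix $\nu$ over $\Lambda_+$, the matrix $1+\nu$ is
invertible over $\DD$.

$(2)$ Let $P$ be a complex, possibly unbounded, of finitely generated free left
or right $\Lambda$-modules. If $P$ becomes exact over $k$, then it becomes
exact over $\DD$.
\end{lem}

\begin{proof}
(1) Let $v$ be a non-zero row over $k[\mathrm{Aff}]$, and let $c$ be the least
value $\gamma(0)$ of a group element occurring in $v$. By (\ref{incr}), all
group elements occurring in $v\nu$ have values greater than $c$. Thus
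$v(1+\nu)\neq0$. Every non-zero row over $\DD$ has a non-zero left multiple
over $k[\mathrm{Aff}]$, so $1+\nu$ is injective on rows over $\DD$.

(2) Choose a contracting homotopy $h$ over $k$, and view its matrices as
matrices over $\Lambda$. In each degree $dh+hd$ has the form $1+\nu$. Over
$\DD$ it is therefore a null-homotopic automorphism of the complex.
\end{proof}

\subsection{The equation in terms of commutators}\label{sub:comm}

For use in commutative geometry, (\ref{sas}) has to be rewritten. Grade
$M_3(\Lambda)[t^{\pm1}]$ by $\deg t=1$. Put
\[
y_1=aE_{21}t,\quad y_2=\mathrm{diag}(1,2,1)t,\quad y_3=bE_{13}t,\quad
y_4=E_{12}t,\quad y_5=E_{31}t,
\]
and let $\partial_i=[y_i,-]$ and $x=g(E_{11}-E_{33})t^{-7}$.

\begin{lem}\label{lie}
$\partial_5\partial_4\partial_3\partial_2^3\partial_1(x^2)=9x$.
\end{lem}

\begin{proof}
Starting from $x^2=g^2(E_{11}+E_{33})t^{-14}$, the operators $\partial_1$,
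$\partial_2^3$, $\partial_3$, $\partial_4$ successively give
\[
ag^2E_{21}t^{-13},\quad 9ag^2E_{21}t^{-10},\quad -9ag^2bE_{23}t^{-9},\quad
-9ag^2bE_{13}t^{-8}.
\]
Now apply $\partial_5$ and use (\ref{sas}).
\end{proof}

We set $\fa=M_2(k)\otimes M_3(\Lambda)[t^{\pm1}]=M_6(\Lambda)[t^{\pm1}]$, and
denote by $\fa_+$ its ideal $M_6(\Lambda_+)[t^{\pm1}]$.

\section{Direct images}\label{sec:images}

\subsection{Main result and outline of the proof}

\begin{thm}\label{main}
Over every field $k$ of characteristic zero there are a normal projective
variety $X$ and a coherent sheaf $F$ on $X$ with the following properties.
\begin{itemize}
\item[\rm(1)] $X$ has exactly one singular point, and this is a rational
singularity.
\item[\rm(2)] $F$ is the structure sheaf of a closed subscheme isomorphic to
$\Spec k[\varepsilon,\tau]/(\varepsilon,\tau)^2$.
\item[\rm(3)] For every resolution $\pi:\widetilde X\to X$ and every
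$G\in\Db(\widetilde X)$, we have $\RR\pi_*G\not\cong F$.
\end{itemize}
\end{thm}

The proof has three stages. First, Lemma \ref{lie} is used to solve a quadratic
equation in the cohomology of a non-reduced divisor. Secondly, the solution is
extended to a formal neighbourhood of that divisor in a smooth variety $Y$.
There it defines a twisted cohomology functor, which detects a morphism killed
by $\RG$. Finally, a high syzygy of the cone of this morphism is turned into a
module of functions on a new variety, and $F$ is defined by a power of a
non-nilpotent class. We start with two constructions that will each be used
twice.

\subsection{Preparations for the proof}

The first construction is a form of the Bernstein--Gelfand--Gelfand
correspondence. Let $K$ be the Koszul complex of the coordinates on $\PP^m$, so
that $K^{-j}=\bigwedge^j(k^{m+1})\otimes\OO(-j)$. It is an exact, graded
commutative dg algebra. Let $A$ be a complex of vector bundles in degrees
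$[0,m]$ on a variety $B$, and let $p:B\times\PP^m\to B$ be the projection.
Write $\fB(A)$ for the sheaf of cocycles of degree zero in $A\boxtimes K$, and
$\sigma_{\geq0}$ for brutal truncation.

\begin{lem}\label{bgg}
The functor $\fB$ is exact and takes values in vector bundles. The inclusions
\[
p^*A\longrightarrow\sigma_{\geq0}(A\boxtimes K)\longleftarrow\fB(A)
\]
become isomorphisms under $\RR p_*$, and the second is a quasi-isomorphism. If
$A$ is a graded commutative dg algebra, with or without unit, then both are
multiplicative and $\fB(A)$ is commutative.
\end{lem}

\begin{proof}
The complex $A\boxtimes K$ is a bounded exact complex of vector bundles. This
gives the first assertion and the quasi-isomorphism. The terms of the cokernel
of the first inclusion are sums of bundles $A^i\boxtimes\OO(-j)$ with
$1\leq j\leq i\leq m$, which are killed by $\RR p_*$. The last assertion is
clear.
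\end{proof}

The second construction makes a given subscheme contractible. Let $Q$ be a
smooth variety, projective over an affine variety, and let $D$ be an effective
divisor with equation $q_0\in H^0(\OO(D))$. Assume
\[
H^{>0}(Q,\OO_Q)=0=H^{>0}(D,\OO_D).
\]
Let $q_1,\dots,q_e$ be regular functions on $Q$, where $e\geq0$. Take a
sufficiently high power $\cL$ of an ample line bundle and a surjection
$h:(\cL^{-1})^{\oplus r}\to\OO(D)\oplus\OO^{\oplus e}$. Let $T$ be the total
space of $(\cL^{-1})^{\oplus r}$, with tautological section
$s=(s_1,\dots,s_r)$. Define $Y\subset T$ by the equation
\[
h(s)=(q_0,q_1,\dots,q_e).
\]

\begin{lem}\label{contract}
$(1)$ $Y$ is a smooth variety and $H^{>0}(Y,\OO_Y)=0$.

$(2)$ The morphism $Y\to\Spec H^0(\OO_Y)$ is projective. The open set
$\{s\neq0\}$ is the preimage of an open set, onto which it maps isomorphically.

$(3)$ The subscheme $\{s=0\}$ of $Y$ is $D\cap\{q_1=\dots=q_e=0\}$. If $e=0$
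and $\mathfrak i$ is its ideal, then $\mathfrak i^n/\mathfrak i^{n+1}$ is a
direct sum of copies of $\cL^n|_D$.

$(4)$ Let $Q^\circ\supset D$ be open in $Q$, with preimage $Y^\circ$.
Restriction of functions from $Y^\circ$ to $\{s=0\}$ factors through a
homomorphism of $H^0(\OO_{Q^\circ})$-algebras
\[
H^0(\OO_{Y^\circ})\longrightarrow H^0(\OO_D)/(q_1,\dots,q_e).
\]
\end{lem}

\begin{proof}
(1) As $h$ is surjective, $Y$ is a bundle of affine spaces over $Q$, and the
Koszul algebra of its equations resolves $\OO_Y$ on $T$. The terms of this
resolution are sums of copies of $\OO_T$ and $\OO_T(-D)$, and the latter occur
in negative degrees only. The direct image of $\OO_T$ on $Q$ is
$\bigoplus_n\Sym^n(\cL^{\oplus r})$. By Serre vanishing, only $n=0$ contributes
to the higher cohomology of $\OO_T$ and $\OO_T(-D)$. Thus $H^{>0}(\OO_T)=0$ and
$H^{>1}(\OO_T(-D))=0$, and (1) follows.

(2) Let $\sigma_0,\dots,\sigma_c$ be sections of $\cL$ embedding $Q$ in
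projective $c$-space over the affine base. The functions $\sigma_js_i$ embed
$T$ as a closed subscheme of $Q\times\mathbb A^{r(c+1)}$. So they define a
projective morphism from $Y$ to an affine space over the base. Where
$s_i\neq0$, the point of $Q$ is recovered as $(\sigma_0s_i:\dots:\sigma_cs_i)$.
Hence this morphism is a closed immersion over the complement of the zero
section. Now take the Stein factorisation.

(3) The first claim follows from the equations. If $e=0$, then $D$ has
codimension $r$ in $Y$, so $s$ is a regular section.

(4) Restrict the Koszul algebra in (1) to the zero section of $T$. This gives
the Koszul algebra of $q_0,\dots,q_e$ on $Q$, which is quasi-isomorphic to that
of $q_1,\dots,q_e$ on $D$. Take $\HH^0$ over $Q^\circ$ and use
$H^{>0}(\OO_D)=0$.
\end{proof}

\subsection{A quadratic equation on a non-reduced divisor}

Let $Y_0$ be the variety of tuples $(\ell,\phi_1,\dots,\phi_5)$, where
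$\ell\subset k^2$ is a line and the $2\times2$ matrices $\phi_i$ satisfy
$\mathrm{im}\,\phi_i\subset\ell\subset\ker\phi_i$. This is the total space of
$\OO(-2)^{\oplus5}$ over $\PP^1$; let $C$ be the zero section. The variety
$Y_0$ is smooth of dimension six, it is covered by two affine open sets, and
$H^1(\OO_{Y_0})=0$. It is projective over the graded ring
\[
R_0=H^0(\OO_{Y_0})=\bigoplus_{n\geq0}H^0(\PP^1,\OO(2n))\otimes\Sym^n(k^5).
\]
The $\phi_i$ have trace zero, and their $15$ independent entries are a basis in
degree one. So for each $i$ there is a surjection
$R_0\to S_i:=k[\varepsilon]/(\varepsilon^2)$ sending $\phi_i$ to
$\varepsilon\,\mathrm{diag}(1,-1)$ and the other $\phi_j$ to zero. Let
$\eta_i\in\Ext^1_{R_0}(k,k)$ be the class of $S_i$.

Since $\phi_i\phi_j=0$ for all $i,j$, the element
$\phi=\sum_i\phi_i\otimes y_i\in R_0\otimes\fa$ has degree one and square zero.
It vanishes on $C$. We obtain two complexes of free $R_0$-modules,
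\[
L_+=(R_0\otimes\fa_+,\,[\phi,-])\qquad\text{and}\qquad
L_0=(R_0\otimes k^6[t^{\pm1}],\,\phi),
\]
where $\fa$ acts on $k^6[t^{\pm1}]$ through $\fa/\fa_+$. Tensoring with either
of them preserves exactness of bounded complexes. So
\[
\Psi(M)=H^*(M\otimes_{R_0}L_+)\qquad\text{and}\qquad
\Theta(M)=H^*(M\otimes_{R_0}L_0)
\]
are cohomological functors on the bounded derived category of all
$R_0$-modules. We have $\Psi(k)=\fa_+$, and computing the connecting map of
$S_i$ gives
\begin{equation}\label{eta}
\Psi(\eta_i)(E_{11}\otimes w)=\pm E_{11}\otimes\partial_iw.
\end{equation}
As $y_2$ is invertible,
\begin{equation}\label{nonnil}
\Theta(S_2)=0,\quad\text{and }\Theta(\eta_2)\text{ is invertible on }
\Theta(k)\neq0.
\end{equation}
Thus $\eta_2$ is not nilpotent. It is the class announced in the introduction.

Let $\cG=\OO_{Y_0}\otimes_{R_0}L_+$, a sheaf of dg algebras without unit. Let
$\cN\subset\cG$ be the dg subalgebra with $\cN^j=\cG^j$ for $j<0$,
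$\cN^0=d\cG^{-1}$ and $\cN^j=0$ for $j>0$. Tensor products with $\cG$, $\cN$
and $\OO_C$ will be taken over $\OO_{Y_0}$.

\begin{defn}
A \emph{two-step algebra} on a variety $f:B\to Y_0$ is a bounded complex $\cA$
of coherent sheaves, with the structure of a dg $\OO_B$-algebra without unit,
together with a subcomplex $\cA''$ such that $\cA\cA\subset\cA''$ and
$\cA\cA''=0=\cA''\cA$. The terms of $\cA''$ and of $\cA'=\cA/\cA''$ are
required to be flat over $Y_0$.

It is \emph{good} if there is $\xi\in\HH^1(\cA'\otimes\cN)$ such that
\[
\delta\xi+\xi^2=0\ \text{ in }\HH^2(\cA''\otimes\cN)\qquad\text{and}\qquad
\xi|_C\neq0\ \text{ in }\HH^*(\cA'\otimes\OO_C)\otimes_k\fa_+.
\]
Here $\delta$ is the connecting map, and $\xi|_C$ is induced by
$\cN\to\OO_C\otimes_k\fa_+$.
\end{defn}

By flatness and the projection formula, the three groups in this definition
depend only on $\RR f_*\cA'$ and $\RR f_*\cA''$. Consider a morphism of
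two-step algebras, possibly lying over a morphism of varieties over $Y_0$. We
call it an \emph{equivalence} if it induces isomorphisms on these two
complexes. In that case its source is good if and only if its target is.

\begin{lem}\label{first}
On $Y_0$ there is a good, graded commutative two-step algebra $N$ with
$\RG(N)=0$. Here $N'\cong\OO_C[-8]$ consists of vector bundles in degrees
$[3,8]$, and $N''$ consists of vector bundles in degrees at least two.
\end{lem}

\begin{proof}
Let $\pi_0:Y_0\to\Spec R_0$ be the projection. Since $Y_0$ has cohomological
dimension one, $\pi_0^!k$ has its (coherent) cohomology sheaves $\mathcal H^j$
in degrees $j\geq-1$, and there are exact sequences
\[
0\to H^1(\mathcal H^{j-1})\to\HH^j(\pi_0^!k)\to H^0(\mathcal H^j)\to0.
\]
By duality, $\RG(\pi_0^!k)=k$. So $\RG(\mathcal H^j)=0$ for $j\geq1$, and
$\Omega:=\tau_{\leq7}\pi_0^!k$ satisfies $\RG(\Omega)=k$. By adjunction, $\RG$
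induces bijections
\[
\Hom(\OO_C[-j],\Omega)\cong\Ext^j_{R_0}(k,k)\qquad(j\leq7).
\]
Let $\Kos$ be the Koszul algebra resolving $\OO_C$; it lies in degrees
$[-5,0]$. The classes $1$ and $\pm\frac19\eta_5\eta_4\eta_3\eta_2^3\eta_1$,
with a sign to be fixed below, give morphisms
\[
e:\Kos[-9]\to\Omega[-9]\qquad\text{and}\qquad\mu:\Kos[-16]\to\Omega[-9].
\]

Choose a bounded complex of vector bundles $N''\cong\Omega[-9]$ such that $e$
and $\mu$ are chain maps to $N''$. (Represent the dual of $(e,\mu)$ by a roof
of bounded complexes of vector bundles, and dualise again.) The complex $N''$
is exact in degrees below $8$. So the cokernel of its differential into degree
two is a sixth syzygy on a smooth sixfold, hence locally free. We may therefore
replace $N''$ by $\tau_{\geq2}N''$.

Let $N$ be the cone of $e$. It contains $N''$, with quotient $N'=\Kos[-8]$, and
$\RG(N)=0$. Define its product to be the composite
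\[
N\otimes N\to N'\otimes N'\to\Kos[-16]\stackrel{\mu}{\to}N''\subset N.
\]
This is graded commutative because $8$ is even, and all triple products vanish.

We have $\HH^1(N'\otimes\cG)=\fa_+^{-7}=\HH^2(N''\otimes\cG)$, both groups
being a component of $\Psi(k)$. Let $\xi$ correspond to $E_{11}\otimes x$. Then
$\delta\xi=\pm E_{11}\otimes x$. The isomorphism
$\HH^*(\Kos\otimes\cG)\cong\fa_+$ is multiplicative, so $\xi^2$ is the image of
$E_{11}\otimes x^2$ under $\Psi(\RG\mu)$. By (\ref{eta}) and Lemma \ref{lie},
one choice of the sign gives $\delta\xi+\xi^2=0$. The map
$N'\otimes\OO_C\to\OO_C[-8]$ sends $\xi|_C$ to $E_{11}\otimes x\neq0$.

It remains to pass from $\cG$ to $\cN$. The complex $\cG/\cN$ lies in
non-negative degrees, so $\HH^1(N'\otimes\cG/\cN)=0=\HH^1(N''\otimes\cG/\cN)$.
Thus $\xi$ lifts to $\HH^1(N'\otimes\cN)$, and $\HH^2(N''\otimes\cN)$ embeds in
$\HH^2(N''\otimes\cG)$.
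\end{proof}

\begin{prop}\label{divisor}
There are a smooth variety $Q$, a projective morphism $f:Q\to Y_0$ and divisors
$0=D_0\leq D_1\leq D_2\leq D_3$, with $D_{j+1}\leq D_j+D_1$, such that:
\begin{itemize}
\item[\rm(1)] $H^{>0}(\OO_Q)=0$ and $\RG(\OO_{D_3})=R_0$.
\item[\rm(2)] The sheaves $\mathcal F_j=\OO(-D_j)/\OO(-D_{j+1})$, $j=0,1,2$,
are flat over $Y_0$. Moreover $\RR f_*\mathcal F_0=\OO_{Y_0}$ and
$\RR f_*\mathcal F_1\cong\OO_C[-8]$.
\item[\rm(3)] $\OO(-D_1)/\OO(-D_3)$, with the subsheaf $\mathcal F_2$, is a
good two-step algebra.
\end{itemize}
\end{prop}

\begin{proof}
Choose $m\geq16$ such that the algebra $N$ of Lemma \ref{first} lies in degrees
$[0,m]$, and put $B=Y_0\times\PP^m$. By Lemma \ref{bgg}, $\fB(N)$ is a
commutative two-step algebra on $B$, connected to $N$ by equivalences. The
bundle $J'=\fB(N')$ is a subbundle of $(N'\boxtimes K)^0$. Hence $\Sym^2J'$ is
a subbundle of $\mathcal S=\Sym^2((N'\boxtimes K)^0)$. The bundle $\mathcal S$
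is a sum of bundles from $Y_0$ twisted by $\OO(-j)$ with $6\leq j\leq16$, so
its derived direct image on $Y_0$ is zero. Put
\[
J=\fB(N)\oplus\mathcal S,\qquad J''=\fB(N'')\oplus\mathcal S.
\]
Define a product $\Sym^2J'\to J''$ by using the product of $\fB(N)$ in the
first component and the inclusion in the second. Then $J\to\fB(N)$ is an
equivalence. Moreover, the product makes $\Sym^2J'$ a subbundle of $J''$.

Let $P=\Proj_B\Sym(\OO\oplus J)$. Its open subset $\Spec_B\Sym J$ contains the
finite $B$-schemes
\[
B\subset\Spec_B(\OO\oplus J')\subset\Spec_B(\OO\oplus J).
\]
Let $I_1\supset I_2\supset I_3$ be their ideals in $\OO_P$. Locally on $B$, the
bundle $J$ has a basis consisting of lifts $z_i$ of a basis of $J'$, their
products $u_{il}\in J''$ for $i\leq l$, and further elements $w_n\in J''$. Use
\[
z_i,\qquad w_n,\qquad v_{il}=u_{il}-z_iz_l
\]
as polynomial generators of $\Sym J$, and give them weights $1$, $2$ and $3$.
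Monomials of weight at least $j$ lie in $I_j$, and the other monomials map to a
basis of the quotient by $I_j$. So $I_j$ is spanned by the monomials of weight
at least $j$. In particular it is integrally closed, and
$I_1I_j\subset I_{j+1}$ for $j=1,2$.

Apply functorial principalisation \cite[Theorem 3.35]{Ko} to $I_1I_2I_3$. This
is a sequence $\rho:Q\to P$ of blow-ups in smooth centres. It makes the ideal
invertible, is an isomorphism away from its zero set, and commutes with smooth
morphisms. Each factor $I_j\OO_Q$ is then invertible, say $I_j\OO_Q=\OO(-D_j)$.
By functoriality, over $\Spec_B\Sym J$ the whole configuration is, locally on
$B$, a product with $B$. This proves flatness of the $\mathcal F_j$.

We have $\RR\rho_*\OO_Q=\OO_P$, and we claim that $\RR\rho_*\OO(-D_j)=I_j$. In
the local model, $\rho$ factors through the normalised blow-up of the monomial
ideal $I_j$. This is a toric variety, so it has rational singularities. On it
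$I_j$ generates a globally generated line bundle. The higher cohomology of that
bundle vanishes \cite[Section 3.5]{Fu}, and its sections form the integral
closure of $I_j$. The claim follows.

Consequently $J=I_1/I_3\to\OO(-D_1)/\OO(-D_3)$ is an equivalence. This gives
(2) and (3). Finally, $\RG(\OO_Q)=R_0$ and $\RG(J)=\RG(N)=0$ give (1).
\end{proof}

\subsection{Twisted cohomology}

Apply Lemma \ref{contract} to $Q$ and $D=D_3$, with $e=0$. By Serre vanishing
we may choose $\cL$ so that also
\begin{equation}\label{serre}
R^if_*(\mathcal F_j\otimes\cL^n)=0\qquad(i>0,\ n>0,\ j=0,1,2).
\end{equation}
We obtain a smooth variety $Y\supset D_3$, projective over the $R_0$-algebra
$R=H^0(\OO_Y)$, with $H^{>0}(\OO_Y)=0$. Restriction to $D_3$ is a retraction
$R\to R_0$. Through it, $k$ and $S_2$ become $R$-modules and $\eta_2$ becomes a
class in $\Ext^1_R(k,k)$. Let $Z\subset Y$ be the reduced fibre over the point
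$R\to k$. It is projective over $k$. As a set it is $D_3\times_{Y_0}C$, because
$D_3$ is cut out in $Y$ by the global functions $\sigma_js_i$. The functor
$\Theta$ is applied to complexes of $R$-modules by restriction to $R_0$.

\begin{prop}\label{twist}
There is a cohomological functor $\Phi$ on $\Db_Z(Y)$ such that:
\begin{itemize}
\item[\rm(1)] If $\Theta(\RG G)=0$, then $\Phi(G)=0$.
\item[\rm(2)] There is a morphism $\theta:U'\to U$ in $\Db_Z(Y)$ with
$\Phi(\theta)\neq0$, whereas $\RG U\cong k$ and $\RG\theta=0$ in the derived
category of $R$.
\end{itemize}
\end{prop}

Let $\mathfrak i\subset\mathfrak j$ be the ideals of $D_3\supset D_1$ in
$\OO_Y$, and fix a finite affine cover of $Y$. Let $\xi$ be a class provided by
Proposition \ref{divisor}(3). The proof needs the following lemma.

\begin{lem}\label{mc}
There are compatible elements
$\beta_n\in\check C(\mathfrak j/\mathfrak i^n\otimes\cN)$ of degree one, for
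$n\geq1$, such that $d\beta_n+\beta_n^2=0$ and the image of $\beta_1$ in
$\check C(\mathcal F_1\otimes\cN)$ represents $\xi$.
\end{lem}

\begin{proof}
Lift a cocycle representing $\xi$ to
$\beta\in\check C(\mathfrak j/\mathfrak i\otimes\cN)$. Then $d\beta+\beta^2$
represents $\delta\xi+\xi^2=0$. So it equals $d\gamma$ for some
$\gamma\in\check C(\mathcal F_2\otimes\cN)$, and we put $\beta_1=\beta-\gamma$.

Suppose $\beta_n$ has been found. By Lemma \ref{contract}(3) and Proposition
\ref{divisor}(2), $\mathfrak j/\mathfrak i^n$ is flat over $Y_0$. So the kernel
of the surjection
\[
\check C(\mathfrak j/\mathfrak i^{n+1}\otimes\cN)\to
\check C(\mathfrak j/\mathfrak i^n\otimes\cN)
\]
is the square-zero ideal
$\mathfrak k=\check C(\mathfrak i^n/\mathfrak i^{n+1}\otimes\cN)$. Let $\beta$
be a lift of $\beta_n$. Then $\omega=d\beta+\beta^2$ lies in $\mathfrak k$. The
operator $d_\beta=d+[\beta,-]$ is a differential on $\mathfrak k$, and
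$d_\beta\omega=0$. If $\omega=d_\beta\gamma$ with $\gamma\in\mathfrak k$, then
$\beta_{n+1}=\beta-\gamma$ is as required. It therefore suffices to prove
$H^2(\mathfrak k,d_\beta)=0$.

Filter $\mathfrak i^n/\mathfrak i^{n+1}$ by its products with the ideals
$\OO(-D_j)$. The operator $[\beta,-]$ raises this filtration, since
$D_{j+1}\leq D_j+D_1$. So the subquotients of $(\mathfrak k,d_\beta)$ are sums
of the complexes $\check C(\mathcal F_j\otimes\cL^n\otimes\cN)$ with their
usual differentials. Their second cohomology is
\[
\HH^2\big(Y_0,\ \RR f_*(\mathcal F_j\otimes\cL^n)\otimes^{\mathbf L}\cN\big).
\]
By (\ref{serre}) and the definition of $\cN$, the complex of coefficients has
no cohomology sheaves in positive degrees. As $Y_0$ is covered by two affine
open sets, the group vanishes.
\end{proof}

{\bf Proof of Proposition \ref{twist}.}
Let $\alpha_n\in\check C(\OO_Y/\mathfrak i^n)\otimes_k\fa$ be the sum of $\phi$
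and the image of $\beta_n$. With $d$ now denoting the \v{C}ech differential,
$d\alpha_n+\alpha_n^2=0$. Let $G$ be a bounded complex of coherent sheaves
supported on $Z$. It is killed by some $\mathfrak i^n$, and
\[
W(G)=\big(\check C(G)\otimes_k\Lambda^6[t^{\pm1}],\ d+\alpha_n\big)
\]
is a complex of right $\Lambda$-modules which does not depend on $n$. The
construction is a dg functor in $G$. Define
\[
\Phi(G)=H^*(W(G)\otimes_\Lambda\DD).
\]
Since $\beta_n$ has coefficients in $\fa_+$, we have
$H^*(W(G)\otimes_\Lambda k)=\Theta(\RG G)$.

(1) Filter $G$ by the powers of the ideal of $Z$. This filtration is finite,
and $\alpha_n$ raises it because its coefficients vanish on $Z$. Split the
induced filtration of $\check C(G)$ as a graded vector space. The differential
of $W(G)$ is then that of $\check C(\mathrm{gr}\,G)$ plus an operator raising
the filtration. Choose a contraction of $\check C(\mathrm{gr}\,G)$ onto its
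cohomology $H$, respecting the filtration degree. The homological perturbation
lemma applies, and its series are finite. It shows that $W(G)$ is homotopy
equivalent over $\Lambda$ to a complex with underlying module
$H\otimes_k\Lambda^6[t^{\pm1}]$. As $Z$ is projective, $H$ is finite
dimensional. So each term of that complex is finitely generated and free, and
Lemma \ref{spec}(2) gives (1).

In particular, $\Phi$ kills exact complexes. Hence it defines a cohomological
functor on $\Db_Z(Y)$.

(2) Put $C_j=D_j\times_{Y_0}C$ and $\mathcal J=\mathcal F_1\otimes\OO_C$. By
flatness there is an exact sequence
\[
0\to\mathcal J\to\OO_{C_2}\to\OO_{C_1}\to0.
\]
Let $\theta_0:\OO_{C_1}[-1]\to\mathcal J$ be its connecting morphism. By
Proposition \ref{divisor}(2), $\RG(\OO_{C_1})=k$, and
$\RG(\mathcal J)=\RG(N'\otimes\OO_C)$ lies in degrees at least three. Thus
$H^0(\OO_{C_2})\to\RG(\OO_{C_2})\to\RG(\OO_{C_1})$ is an isomorphism in the
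derived category of $R$, and $\RG\theta_0=0$.

Let $V=\DD^6[t^{\pm1}]$, a faithful $\fa$-module. On complexes of
$\OO_{C_1}$-modules $\alpha_n$ acts as zero, so that
$\Phi=\HH^*(-)\otimes_kV$ there. This applies to $\OO_{C_1}$, and to
$\mathcal J$ because $D_2\leq2D_1$. Applying $d+\alpha_n$ to $1\otimes v$ on
$C_2$ shows that, up to sign, $\Phi(\theta_0)$ is the map
\[
V\to H^*(\mathcal J)\otimes_kV,\qquad v\mapsto\xi|_C\cdot v.
\]
As $\xi|_C\neq0$, there is a graded subspace $H'\subset H^*(\mathcal J)$ of
codimension one with $\xi|_C\notin H'\otimes\fa_+$. Let $U$ be the cone of the
evaluation map $H'\otimes_k\OO_{C_1}\to\mathcal J$ in $\Db(C_1)$. Then
$\HH^*(U)=H^*(\mathcal J)/H'$. After a shift, the composite of $\theta_0$ with
$\mathcal J\to U$ has the required properties. $\square$

\subsection{Completion of the proof}

{\bf Proof of Theorem \ref{main}.}

{\it Step 1: a syzygy.} Take $\theta$ from Proposition \ref{twist}, and let
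$\iota:U\to U''$ be the map to its cone. Since $\RG\theta=0$, there is a
morphism $\kappa:\RG U''\to k$ with $\kappa\circ\RG\iota=1$.

Resolve $\RG U''$ by a bounded above complex of finitely generated free
$R$-modules. For large $n$, let $P$ be the subcomplex in degrees greater than
$-n$. Define $\cE^\bullet\in\Db(Y)$ by the triangle
\[
P\otimes_R\OO_Y\longrightarrow U''\stackrel{\jmath}{\longrightarrow}
\cE^\bullet[n]\longrightarrow P\otimes_R\OO_Y[1].
\]
For $n$ large enough, $\RG\cE^\bullet$ is a module $M$ in degree zero, and
$\cE^\bullet$ has Tor-amplitude in an interval $[0,m]$. As $\Hom(P,k[n])=0$,
there is an $R$-linear map $\lambda:M\to k$ with
\begin{equation}\label{lambda}
\lambda[n]\circ\RG\jmath=\eta_2^n\circ\kappa.
\end{equation}
It is surjective, because $\eta_2^n\neq0$.

Represent $\cE^\bullet$ by vector bundles in degrees $[0,m]$, and let
$\cE=\fB(\cE^\bullet)$ on $B'=Y\times\PP^m$. Lemma \ref{bgg} gives a morphism
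$p^*\cE^\bullet\to\cE$ in $\Db(B')$ which identifies $\RG\cE$ with $M$.
\smallskip

{\it Step 2: the variety and the sheaf.} Let $Q'$ be the blow-up of
$\Proj_{B'}\Sym(\OO\oplus\cE)$ along the zero section of $\Spec_{B'}\Sym\cE$,
and let $D'$ be twice the exceptional divisor. Then $H^{>0}(\OO_{Q'})=0$, and
\[
\RG(\OO_{D'})=\RG(\OO_{B'}\oplus\cE)=R\oplus M
\]
is the trivial square-zero extension. Let $q_1,\dots,q_e$ generate the kernel
of $R\to S_2$. Lemma \ref{contract} yields a smooth variety $Y'$ and a
projective birational morphism $\pi':Y'\to X'=\Spec H^0(\OO_{Y'})$ with
$\RR\pi'_*\OO_{Y'}=\OO_{X'}$. So $X'$ is normal and has rational singularities.

Let $Q^\circ\subset Q'$ and $Y^\circ\subset Y'$ be the preimages of
$\Spec_{B'}\Sym\cE$. Elements of $M$ define functions on these open sets. Lemma
\ref{contract}(4) and $\lambda$ give surjective ring homomorphisms
\begin{equation}\label{F}
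H^0(\OO_{Y^\circ})\to(R\oplus M)/(q_1,\dots,q_e)\to
F:=S_2\oplus k\tau=k[\varepsilon,\tau]/(\varepsilon,\tau)^2.
\end{equation}
Their composite maps $R$ onto $S_2$ and sends $v\in M$ to $\lambda(v)\tau$. The
middle ring is local artinian with residue field $k$. Hence $\pi'$ maps
$\{s=0\}$ to a single point $o$, and it is an isomorphism over
$X'\setminus\{o\}$. Therefore $Y^\circ$ is the preimage of an open
neighbourhood $X^\circ$ of $o$, and $H^0(\OO_{Y^\circ})=H^0(\OO_{X^\circ})$.
The localisation of this ring at $o$ is $\OO_{X',o}$. So (\ref{F}) makes $F$
the structure sheaf of a subscheme supported at $o$.
\smallskip

{\it Step 3: $F$ does not lift to $Y'$.} Suppose $\RR\pi'_*G\cong F$ with
$G\in\Db(Y')$. Then $G$ is supported on the fibre over $o$. This fibre is
projective, lies in $Y^\circ$, and is mapped into $Z$ by the projection
$\psi:Y^\circ\to Y$. Hence
\[
G_1:=\RR\psi_*(G|_{Y^\circ})\in\Db_Z(Y),\qquad\text{and}\qquad
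\RG G_1=S_2\oplus k\tau\ \text{ over }R.
\]
On $Y^\circ$, compose the pull-back of $p^*\cE^\bullet\to\cE$, the tautological
map from the pull-back of $\cE$ to $\OO_{Y^\circ}$, and the section
$\OO_{Y^\circ}\to G$ given by $1\in F$. By adjunction we obtain a morphism
$\chi:\cE^\bullet\to G_1$. By (\ref{F}), $\RG\chi$ is the map
$v\mapsto\lambda(v)\tau$. Consider
\[
\zeta=\chi[n]\circ\jmath\circ\iota:\ U\longrightarrow G_1[n].
\]
By (\ref{lambda}), $\RG\zeta:k\to S_2[n]\oplus k[n]$ has components $0$ and
$\eta_2^n$. By (\ref{nonnil}), $\Theta(\RG\zeta)$ is invertible. Proposition
\ref{twist}(1), applied to the cone of $\zeta$, shows that $\Phi(\zeta)$ is
invertible. But $\iota\circ\theta=0$, and so $\zeta\circ\theta=0$. This forces
$\Phi(\theta)=0$, a contradiction.
\smallskip

{\it Step 4: compactification and other resolutions.} Take a projective closure
of $X'$ and resolve its singularities other than $o$, without changing $X'$.
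Call the result $X$. Suppose $F\cong\RR\pi_*G$ for a resolution
$\pi:\widetilde X\to X$ and some $G\in\Db(\widetilde X)$. Choose a resolution
of $X'$ dominating both $Y'$ and $\pi^{-1}(X')$. Pull $G$ back to it and push
the result forward to $Y'$. Since $\widetilde X$ is smooth, this gives a
bounded complex. By the projection formula its direct image is $F$,
contradicting Step 3. This proves (3). In particular the identity of $X$ is not
a resolution, so $o$ is singular. $\square$
\medskip

\noindent{\bf Remark.} The sheaf $F$ has a composition series whose three
factors are direct images; each is the direct image of a rational point of the
fibre over $o$. So the essential image of $\RR\pi_*$ is not closed under
extensions, and the cones in the theorem of Mauri and Shinder cannot be
avoided. The dimension of $X$ is very large. By \cite{SS}, any projective
example has dimension at least four; we do not know the minimum.

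\section{Smashing subcategories}\label{sec:tel}

For non-commutative algebras, equation (\ref{sas}) can be imposed directly by
relations. This leads to small examples, over an arbitrary field $k$.

\subsection{Definitions and main result}

Let $\cT$ be a compactly generated triangulated category. A localising
subcategory $\cX$ is \emph{smashing} if its inclusion has a right adjoint and
$\cX^\perp$ is closed under coproducts. The \emph{telescope conjecture} for
$\cT$ asserts that every smashing subcategory is generated by compact objects
of $\cT$. The conjecture of Krause and Solberg (\cite{KS}, see also \cite{AST})
is the following statement about all modules over an Artin algebra.
\begin{itemize}
\item[(KS)] Let $(\cX,\mathcal Y)$ be a complete hereditary cotorsion pair with
both classes closed under direct limits. Then every module in $\cX$ is a direct
limit of finitely generated modules in $\cX$.
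\end{itemize}

Let $A$ be the algebra with vertices $0,1,2$, arrows $z,x,b,q$ from $0$ to $1$,
arrows $z',x',a',p'$ from $1$ to $2$, and relations
\begin{equation}\label{rel}
z'x=x'z,\qquad p'z=a'x,\qquad z'q=x'b,\qquad z'x=p'q.
\end{equation}
Paths are composed from right to left. This algebra has dimension $3+8+12=23$
and global dimension two. Let
\[
\widehat A=\big(A\ltimes\Hom_k(A,k)\big)\otimes_kk[\varepsilon]/(\varepsilon^2),
\]
a symmetric algebra of dimension $92$.

\begin{thm}\label{tel}
$(1)$ The telescope conjecture fails for $\mathrm D(\Mod A)$.

$(2)$ The telescope conjecture fails for the stable category of
$\Mod\widehat A$.

$(3)$ Conjecture {\rm(KS)} fails for $\widehat A$.
\end{thm}

\noindent{\bf Remark.} The global dimension in (1) is the smallest possible,
by \cite{KSt}.

\subsection{Proof of the main result}

We say that a homological functor \emph{kills} an object or a morphism if it
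vanishes on all its shifts. The following lemma is a variant of Krause's
construction of smashing subcategories from idempotent ideals \cite{Kr}.

\begin{lem}\label{crit}
Let $H_0,H_1$ be homological functors on $\cT$ which preserve coproducts.
Assume that $H_1$ kills every compact object killed by $H_0$. Let $\cT'$ be the
quotient of $\cT$ by the localising subcategory generated by a set $\mathcal S$
of compact objects killed by $H_0$. Suppose that a compact object $c$ of $\cT'$
has endomorphisms with $x=ux^2v$, where $x$ is killed by $H_0$ but not by
$H_1$.

Then $\cT$ has a smashing subcategory $\cX$ such that $H_1$ kills all compact
objects of $\cT$ lying in $\cX$, but not all objects of $\cX$.
\end{lem}

\begin{proof}
Both functors factor through $\cT'$. Let $I$ be the set of products $u'xv'$
with $u',v'\in\End(c)$. Let $\cX'\subset\cT'$ be the localising subcategory
generated by the homotopy colimits of all sequences $c\to c\to\cdots$ of maps
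in $I$. Then $H_0$ kills $\cX'$.

Each element of $I$ is a composite of two elements of $I$. So, starting from
$g_0=x$, we can write $g_{n-1}=g_n\circ f_n$ with $f_n,g_n\in I$. The maps
$g_n$ show that $x$ factors through the homotopy colimit of $f_1,f_2,\dots$.
Hence $H_1$ does not kill $\cX'$. It also follows that $\Hom(x,M[i])=0$ for all
$i$ whenever $M\in\cX'^\perp$. The converse holds by the Milnor sequence for
homotopy colimits. As $c$ is compact, this description shows that $\cX'^\perp$
is closed under coproducts.

Let $\cX$ be the preimage of $\cX'$ in $\cT$. It is generated by a set, so its
inclusion has a right adjoint. The subcategory $\mathcal S^\perp$ of objects
right orthogonal to all shifts of $\mathcal S$ is closed under coproducts. The
equivalence $\mathcal S^\perp\simeq\cT'$ identifies $\cX^\perp$ with
$\cX'^\perp$. Thus $\cX$ is smashing. Its compact objects are killed by $H_0$,
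and therefore by $H_1$.
\end{proof}

{\bf Proof of Theorem \ref{tel}.}
Let $W$ be the $\Lambda$-$A$-bimodule with a copy of $\Lambda$ at each vertex,
on which the arrows act by right multiplication as follows:
\[
z,z'\mapsto1,\qquad x,x'\mapsto g,\qquad a'\mapsto a,\qquad b\mapsto b,\qquad
p'\mapsto ag,\qquad q\mapsto gb.
\]
The relations (\ref{rel}) hold by (\ref{sas}). For a left $A$-module $M$,
consider the bar complex
\[
\mathrm{Bar}(M)=\bigoplus_{j=0}^2W\otimes(\rad A)^{\otimes j}\otimes M,
\]
with tensor products over the span of the three vertex idempotents. It computes
$W\otimes_A^{\mathbf L}M$, is exact in $M$ and commutes with direct limits. Its
terms are free $\Lambda$-modules, finitely generated when $M$ is finite
dimensional.

(1) For a complex $M$, form the total complex and put
\[
H_0(M)=H^0(k\otimes_\Lambda\mathrm{Bar}(M)),\qquad
H_1(M)=H^0(\DD\otimes_\Lambda\mathrm{Bar}(M)).
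\]
By Lemma \ref{spec}(2), $H_1$ kills each perfect complex killed by $H_0$. The
arrows define maps between the three indecomposable projective modules. Let
$\mathcal S$ consist of the cones of $z$ and $z'$; they are killed by $H_0$.
The quotient functor to $\cT'$ preserves compact objects. In $\cT'$, the maps
$z$ and $z'$ identify the three projective modules with one object $c$. By
(\ref{rel}), the endomorphism $x$ of $c$ is then a composite of $a'$, $x$, $x$
and $b$. It acts as zero on $H_0(c)=k$ and as right multiplication by $g\neq0$
on $H_1(c)=\DD$. Both functors vanish on the other shifts of $c$. So Lemma
\ref{crit} applies, and the resulting smashing subcategory is not generated by
compact objects.

(2) An $\widehat A$-module $M$ restricts to an $A$-module with an endomorphism
$\varepsilon$ of square zero. Add $(-1)^j\varepsilon$ to the bar differential
on the $j$-th summand of $\mathrm{Bar}(M)$. This gives a $\Lambda$-module with
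an endomorphism of square zero. Let $H_0(M)$ and $H_1(M)$ be its homology over
$k$ and over $\DD$.

Short exact sequences give periodic long exact sequences for both functors.
Projective $\widehat A$-modules are exact with respect to $\varepsilon$, so
filtering by $j$ shows that both functors vanish on them. Hence $H_0$ and $H_1$
are homological functors on the stable category, invariant under shift. Its
compact objects are the finite dimensional modules. By Lemma \ref{spec}(2),
applied to a complex of period one, $H_1$ kills each such module killed by
$H_0$. View the projective $A$-modules as $\widehat A$-modules through the
surjection $\widehat A\to A$. On these modules and the maps between them, $H_0$
and $H_1$ take the same values as in (1). So Lemma \ref{crit} applies as
before, and gives a smashing subcategory $\cX$ not generated by compact
objects.

(3) Over a self-injective Artin algebra, the modules in a smashing subcategory
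and those in its right orthogonal form a complete hereditary cotorsion pair
with both classes closed under direct limits \cite[Section 7]{KS}. Apply this
to $\cX$ from (2). The functor $H_1$ commutes with direct limits of modules and
vanishes on the finitely generated modules in $\cX$. It does not vanish on all
of $\cX$, so (KS) fails. $\square$

\end{document}
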